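# Sampling Convex Bodies with a Sublinear Number of Projections

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that a nearly uniform point of an isotropic convex body in $\mathbb R^d$ can be generated from a warm start with $\tilde O(d^{1-c})$ Euclidean projections onto the body, where $c=1/680$. The error is measured in total variation, and no regularity of the boundary is assumed. To our knowledge, this is the first bound that is sublinear in the dimension. The sampler projects a randomly perturbed point, with the perturbation calibrated so that the projection is nearly unbiased. The derivative of this one projection describes most nearby constraints at once, which lets a kinetic Markov chain avoid most of its collisions with the boundary.

## 1 Introduction

Constraint sets in statistics and optimization are often handled through a routine that returns the nearest feasible point. Such a routine makes point estimation easy. Uncertainty quantification requires sampling from the set, and it is natural to ask how many calls to the same routine one sample costs.

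Bubeck, Eldan and Lehec (2018) proved a polynomial bound for the projected Langevin algorithm, and Brosse et al. (2017) and Lehec (2023) obtained further bounds for related schemes. For an isotropic body and a warm start, $\tilde O(d^2)$ membership queries suffice, using either the ball walk or the proximal sampler (Kannan, Lovász and Simonovits, 1997; Klartag, 2023; Kook, Vempala and Zhang, 2024). Dang and Liang (2026) implement the proximal sampler with stronger oracles, but its step size still leads to a quadratic number of iterations.

Momentum can save a square root, as is known for reflected kinetic dynamics (Du, Feng and Zhu, 2026) and for smooth targets (Chen, Chewi, Lu and Zhang, 2026). For a convex body this points to a barrier at $d$. A billiard trajectory in the isotropic cube meets order $d$ facets in the time it needs to mix. Likewise, a Moreau envelope that is accurate in total variation has smoothness of order $d^2$, whose square root is again $d$. A sublinear method must therefore respect most constraints without ever finding them individually.

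In this work, we settle whether projections can break this barrier: they can, for every isotropic convex body. We do not determine the optimal exponent.

Several ingredients have precedents.

- Solving a randomly perturbed optimization problem is an established route to approximate sampling (Newton and Raftery, 1994; Papandreou and Yuille, 2011). Here it is used only to precondition an exact chain.
- The Gaussian auxiliary variables come from the proximal sampler (Lee, Shen and Tian, 2021).
- The half-turn follows Chen, Chewi, Lu and Zhang (2026), and the bounces are those of Michel, Durmus and Sénécal (2020).
- The mixing proof combines the singular-value gap of Chatterjee (2023) with the Bochner-type test functions of Cao, Lu and Wang (2023).

## 2 Methods

Let $K\subset\mathbb R^d$ be an isotropic convex body, meaning that its uniform law has mean zero and covariance $I$. The oracle returns
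$$P(z)=\arg\min_{p\in K}|p-z|,$$
and we write $D(z)=z-P(z)$. We count oracle calls and assume exact real arithmetic. We are given one point from an *$M$-warm* law, that is, a law with density at most $M$ relative to the uniform law on $K$. Throughout, $\xi$ is a fresh standard Gaussian vector.

For an accuracy $\varepsilon\in(0,1/2)$ and a large universal constant $C_0$, put $N=dM/\varepsilon$ and $L=C_0\sqrt{\log N}$. Set
$$R=d^{1/340},\quad k=R^{34},\quad h=k/d,\quad \tau=Rh,\quad \lambda=R^6,\quad q=\lceil R^{27}\rceil .$$

We first target $\mu\propto e^{-f}$, where $f(x)=2d\,|D(x)|$. The state of the chain is $(x,y,v)$. Under its stationary law $\boldsymbol\pi$,
$$x\sim\mu,\qquad y=x+he,\qquad Y=y+hv,$$
where $e$ and $v$ are independent standard Gaussian vectors.

**Calibration.** Given $Y$, draw standard Gaussians $\xi_1,\dots,\xi_q$. Starting from $a=0$, apply the update
$$a\leftarrow\frac{\lambda}{1+\lambda}\cdot\frac1q\sum_{j=1}^q D(Y+a+\tau\xi_j)\tag{1}$$
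$\lceil2\lambda L^2\rceil$ times, and call the result $\hat a$. From $Y+\hat a$ and fresh randomness, generate a symmetric matrix $J$ with
$$0\preceq J\preceq I,\qquad \mathbb E[J\mid Y,\hat a]=\bar J:=\mathbb E_\xi\nabla P(Y+\hat a+\tau\xi).\tag{2}$$
Any such $J$ will do. Lemma 4 gives one whose product with a vector can be approximated arbitrarily well with two projections. Define
$$\Omega=R^{-1/2}I+(1-R^{-1/2}-h)J,\qquad \Pi=I-\Omega .$$
Then $\Omega\succeq R^{-1/2}I$ and $\Pi\succeq hI$.

**Half-turn.** Fix $Y$ and $\Omega$, and write $v=(Y-y)/h$ and $e=(y-x)/h$. Draw $w\sim N(0,I)$, and for time $\pi$ follow the flow
$$\dot y=hw,\qquad \dot w=v,\qquad \dot x=h\Omega w .\tag{3}$$
Put $n_1=h\Omega\nabla f(x)$ and $n_2=\Pi e$. The flow is interrupted by two kinds of jumps.

- For $j=1,2$, a *bounce* occurs at rate $\langle w,n_j\rangle_+$. It replaces the component of $w$ along $n_j/|n_j|$ by minus an independent Rayleigh variable.
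- At rate $k^{-2}$, the point $x$ is redrawn from its stationary conditional law given $y$.

**Algorithm 1.** *One sweep.*

1. Set $v\leftarrow(1-h)v+\sqrt{2h-h^2}\,\xi$ and $Y=y+hv$.
2. With probability $h$, redraw $(x,y)$ from its stationary conditional law given $Y$. Otherwise, calibrate and run a half-turn.
3. Set $v\leftarrow(y-Y)/h$.

Each step preserves $\boldsymbol\pi$. To check this for the half-turn, let $G=f(x)+|e|^2/2$. The flow preserves Lebesgue measure and $|v|^2+|w|^2$, and it changes $G$ at rate $\langle w,n_1+n_2\rangle$. Relative to the density $\exp(-G-|v|^2/2-|w|^2/2)$, bounce $j$ removes mass at rate $\langle w,n_j\rangle_+$ and returns it at rate $\langle w,n_j\rangle_-$. These contributions cancel. The mean jump rate under this density is finite, so the process does not explode.

**Illustrative example.** For the cube, $P$ clips coordinates, and $\nabla P$ is diagonal with zeros at the clipped ones. Without calibration, a coordinate lying at a facet is clipped with probability about one half. The shift $\hat a$ pushes such coordinates outward until they are almost always clipped. The matrix $\Omega$ then slows them by a factor $R^{-1/2}$, while coordinates far from their facets move at nearly full speed.

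## 3 Theory

The notation $A\lesssim B$ means $A\le CL^CB$ for a universal constant $C$. A quantity is *negligible* if it is $\lesssim N^Ce^{-cL^2}$ for universal $C,c>0$. We denote such quantities by $\iota$. The choice of $C_0$ makes them smaller than any prescribed power of $1/N$.

**Theorem 1.** *There is an algorithm with the following guarantee. Given a projection oracle for an isotropic convex body $K\subset\mathbb R^d$ and a point from an $M$-warm law, it returns a point whose law is within total variation distance $\varepsilon$ of the uniform law on $K$. Its expected number of projections is at most*
$$C\,M\,d^{\,1-1/680}\log^C(dM/\varepsilon),$$
*where $C$ is universal.*

The saving comes from the following properties of the calibrated projection.

**Proposition 1.** *Under $\boldsymbol\pi$:*

1. $\mathbb E|J\nabla f(x)|^2\lesssim d^2/R$.
2. $\mathbb E\langle e,\Pi e\rangle=\mathbb E\langle v,\Pi v\rangle\lesssim R^{13}k$.
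3. *There are a smooth convex function $\Phi\ge0$ and a function $\iota(x)\ge0$ of negligible mean such that*
$$\mathbb E[I-J\mid x]\preceq\nabla^2\Phi(x)+\iota(x)I .$$
*Moreover, $\Phi(x)\lesssim k^3h^2$ outside an event of negligible probability, and $\Phi+|\nabla\Phi|\lesssim N^C(1+|x|)^2$ everywhere.*

Parts 1 and 2 imply that a sweep has only $\tilde O(k/\sqrt R)$ bounces on average. Part 3 shows that the slowed directions are controlled by a convex function of small oscillation. For this reason, slowing them does not delay mixing.

**Theorem 2.** *Let $T$ be the transition operator of Algorithm 1. If $|g|\le1$ and $\mathbb E_{\boldsymbol\pi}g=0$, then in $L^2(\boldsymbol\pi)$,*
$$\|g\|\lesssim h^{-1}\|g-Tg\|+\iota .$$

Thus $\tilde O(d/k)$ sweeps suffice, and the total cost is $\tilde O(d/\sqrt R)$. All proofs are in the Supplementary Material.

## 4 Discussion

Theorem 1 shows that one sample can cost polynomially fewer projections than the body has dimensions. The exponent was chosen to keep the estimates short, and the algorithm is not proposed as a practical method. The result assumes isotropic position and a warm start. Its finite differences also use the exactness of the oracle. Finding the true exponent, and proving a comparable bound for approximate projections, remain open.

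## References

- Ambrosio, Gigli and Savaré (2008). *Gradient Flows in Metric Spaces and in the Space of Probability Measures.*
- Bakry, Gentil and Ledoux (2014). *Analysis and Geometry of Markov Diffusion Operators.*
- Bizeul (2026). Optimal $MM^*$ bounds for convex bodies. arXiv:2607.29458.
- Brosse, Durmus, Moulines and Pereyra (2017). Sampling from a log-concave distribution with compact support with proximal Langevin Monte Carlo. *COLT.*
- Bubeck, Eldan and Lehec (2018). Sampling from a log-concave distribution with projected Langevin Monte Carlo. *Discrete Comput. Geom.*
- Cao, Lu and Wang (2023). On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. *Arch. Ration. Mech. Anal.*
- Chatterjee (2023). Spectral gap of nonreversible Markov chains. Preprint.
- Chen, Chewi, Lu and Zhang (2026). Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler. arXiv:2609.06905.
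- Dang and Liang (2026). Constrained and composite sampling via proximal sampler. arXiv:2602.14478.
- Du, Feng and Zhu (2026). Sharp hypocoercive convergence estimates for underdamped Langevin dynamics with specular reflection. arXiv:2608.17022.
- Gopi, Lee and Liu (2022). Private convex optimization via exponential mechanism. *COLT.*
- Kannan, Lovász and Simonovits (1995). Isoperimetric problems for convex bodies and a localization lemma. *Discrete Comput. Geom.*
- Kannan, Lovász and Simonovits (1997). Random walks and an $O^*(n^5)$ volume algorithm for convex bodies. *Random Structures Algorithms.*
- Klartag (2023). Logarithmic bounds for isoperimetry and slices of convex sets. *Ars Inven. Anal.*
- Kook, Vempala and Zhang (2024). In-and-Out: algorithmic diffusion for sampling convex bodies. *NeurIPS.*
- Lee, Shen and Tian (2021). Structured logconcave sampling with a restricted Gaussian oracle. *COLT.*
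- Lehec (2023). The Langevin Monte Carlo algorithm in the non-smooth log-concave case. *Ann. Appl. Probab.*
- Michel, Durmus and Sénécal (2020). Forward event-chain Monte Carlo. *J. Comput. Graph. Statist.*
- Newton and Raftery (1994). Approximate Bayesian inference with the weighted likelihood bootstrap. *J. R. Stat. Soc. B.*
- Papandreou and Yuille (2011). Perturb-and-MAP random fields. *ICCV.*

---

# Supplementary Material

## A Proof of Main Results

### A.1 Proof Preliminaries

We assume that $d$ exceeds a universal constant, since rejection sampling handles bounded $d$. Write $H$ for differential entropy and $\|\cdot\|_K$ for the gauge of $K$. Matrix norms are Hilbert–Schmidt, and $\|\cdot\|$ applied to a random scalar or vector is its $L^2$ norm. Whenever we discard an event of negligible probability, the variables concerned have moments polynomial in $N$, so the error is negligible.

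We use the following known results.

**(F1)** The body satisfies $B(0,1)\subset K\subset B(0,d+1)$ (Kannan, Lovász and Simonovits, 1995). Also $m:=\mathbb E\|\xi\|_K\le C\log d$ (Bizeul, 2026).

**(F2)** A log-concave law with covariance at most $sI$ has Poincaré constant at most $Cs\log d$ (Klartag, 2023). An $\alpha$-strongly log-concave law has Poincaré constant at most $1/\alpha$.

**(F3)** For smooth convex $U$ with bounded derivatives, the semigroup $P_t$ generated by $\Delta-\langle\nabla U,\nabla\rangle$ satisfies $|\nabla P_t\varphi|\le\|\varphi\|_\infty/\sqrt{2t}$ (Bakry, Gentil and Ledoux, 2014, Section 4.7).

**(F4)** If $Z=X+\tau\xi$, and $X,Y$ have finite second moments with $H(Y)$ finite, then their laws satisfy
$$W_2^2(Z,Y)\le W_2^2(X,Y)+\tau^2\{H(Z)-H(Y)\}.$$
This is the evolution variational inequality for the heat flow (Ambrosio, Gigli and Savaré, 2008).

**(F5)** For convex $\Lambda$-Lipschitz $f$, the law proportional to $\exp\{-f(x)-|x-z|^2/2s^2\}$ can be sampled to total variation error $\delta$ with $(1+\Lambda^2s^2)\,\mathrm{polylog}(d,\Lambda s,1/\delta)$ expected evaluations of $f$ (Gopi, Lee and Liu, 2022).

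For a density proportional to $e^{-U}$ and a vector field $X$, write $\operatorname{div}_UX=\operatorname{div}X-\langle X,\nabla U\rangle$. This function has mean zero, and integration by parts gives
$$\mathbb E(\operatorname{div}_UX)^2=\mathbb E\big[\operatorname{tr}\{(\nabla X)^2\}+\langle X,\nabla^2U\,X\rangle\big].\tag{4}$$

Let $e^{-U_1}$ and $e^{-U_2}$ be the densities of $y$ and $Y$. Both potentials are smooth and convex, with Hessians at most $h^{-2}I$. Their gradients are
$$\nabla U_1=\mathbb E[\nabla f\mid y]=\frac{\mathbb E[e\mid y]}{h},\qquad \nabla U_2=\mathbb E[\nabla f\mid Y]=\frac{\mathbb E[e\mid Y]}{h}=\frac{\mathbb E[v\mid Y]}{h}.\tag{5}$$
Given $Y$, the pair $(e,v)$ is 1-strongly log-concave and independent of $(\hat a,J)$.

**Lemma 1.** *We have $\mu(K)\ge1/2$, $\mu(f>t)\le2e^{-t/2}$ and $\operatorname{Cov}(\mu)\preceq4I$. For $1/d\le s\le1$:*

- *(a) every random vector $Z$ with a density satisfies $H(Z)-\log\operatorname{vol}K-\mathbb E|D(Z)|^2/2s^2\lesssim ds$;*
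- *(b) $|D(x+s\xi)|\lesssim s\sqrt{ds}$ outside an event of negligible probability;*
- *(c) $\mathbb E|\nabla U_2(Y)|^2\lesssim k/h^2$.*

*Proof.* Write $e^{-f(x)}=\Pr\{|D(x)|\le E/2d\}$ with $E$ standard exponential. By (F1), $K+tB(0,1)\subset(1+t)K$. Integrating over $E$ gives the first three claims.

The symmetric set $A=4m(K\cap-K)$ has Gaussian measure at least $1/2$. Shifting a symmetric set by $u$ multiplies its Gaussian measure by at least $e^{-|u|^2/2}$. Therefore
$$\Pr\{z+s\xi\in P(z)+sA\}\ge\tfrac12e^{-|D(z)|^2/2s^2}.$$
Since $P(z)+sA\subset(1+4ms)K$, integration over $z$ gives
$$\int e^{-|D(z)|^2/2s^2}dz\le2e^{4mds}\operatorname{vol}K .\tag{6}$$
The Gibbs variational inequality now proves (a).

For (b), restrict to the event $f(x)\le L^2$. At points with $|D(z)|\ge L^2/d$, the resulting subdensity of $x+s\xi$ is at most $e^{-|D(z)|^2/8s^2}/\operatorname{vol}K$. For $u\ge L^2/d$, its mass on $\{|D|\ge u\}$ is thus at most $2\exp(Cmds-u^2/16s^2)$, by (6).

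For (c), note that $U_2\ge\log\operatorname{vol}K$. The Hessian bound then gives $|\nabla U_2|^2\le2h^{-2}(U_2-\log\operatorname{vol}K)$. Take expectations and apply (a) and (b). ∎

### A.2 Proof of Proposition 1

Let $\mathcal G\ge0$ be convex with 1-Lipschitz gradient, and define
$$\Phi[\mathcal G](Y)=\max_a\big\{\mathcal G(Y+a)-\tfrac12(1+1/\lambda)|a|^2\big\}.$$
This is a convex function of $Y$. The objective is $1/\lambda$-strongly concave in $a$, so its maximizer $a[\mathcal G]$ satisfies
$$|a[\mathcal G]|^2\le2\lambda\Phi[\mathcal G]\le2\lambda(1+\lambda)\mathcal G(Y),\qquad |a[\mathcal G]-a[\mathcal G']|\le\lambda\big|\nabla(\mathcal G-\mathcal G')(Y+a[\mathcal G'])\big|.\tag{7}$$
We apply this to
$$\mathcal D(z)=\tfrac12\mathbb E|D(z+\tau\xi)|^2,\qquad \hat{\mathcal D}(z)=\frac1{2q}\sum_j|D(z+\tau\xi_j)|^2 .$$
The update (1) contracts by the factor $\lambda/(1+\lambda)$ toward $a[\hat{\mathcal D}]$. Hence $|\hat a-a[\hat{\mathcal D}]|\le e^{-L^2}|a[\hat{\mathcal D}]|$.

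Put $\varrho=\tau\sqrt{Rk}=R^{3/2}h\sqrt k$ and $a^*=a[\mathcal D]$. Outside an event of negligible probability, Lemma 1(b) and (7) give
$$\mathcal D(Y)+\hat{\mathcal D}(Y)\lesssim\varrho^2,\qquad |a^*|+|\hat a|\lesssim\lambda\varrho .$$

**The calibrated projection is nearly unbiased.** Let
$$Z=Y+a^*+\tau\xi,\qquad A^2=\mathbb E|a^*|^2,\qquad B^2=\mathbb E|D(Z)|^2 .$$
Use (F4), the bound $H(Y)\ge\log\operatorname{vol}K$, and Lemma 1(a) with $s=2\sqrt\lambda\,\tau$. This gives
$$W_2^2(Z,Y)-A^2-B^2/8\lambda\lesssim d\tau^3\sqrt\lambda=\lambda h^2k .$$
Distance to $K$ is 1-Lipschitz, so
$$B^2\le(1+1/4\lambda)W_2^2(Z,Y)+(1+4\lambda)\mathbb E|D(Y)|^2 .$$
Here $\mathbb E|D(Y)|^2\lesssim h^2k$. Combining the two displays yields
$$2\,\mathbb E\Phi[\mathcal D]=B^2-(1+1/\lambda)A^2\lesssim\lambda h^2k .$$
By (7), $\|a^*\|/\lambda\lesssim h\sqrt k$. The second inequality in (7), with the variance of an average of $q$ conditionally independent terms, gives
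$$\|\hat a-a^*\|\lesssim\lambda^2\varrho/\sqrt q\le h\sqrt k .$$
The map $a\mapsto\nabla\mathcal D(Y+a)-a$ is 1-Lipschitz and equals $a^*/\lambda$ at $a^*$. For $p=P(Y+\hat a+\tau\xi)$ we conclude that
$$\big\|\mathbb E[Y-p\mid Y,\hat a]\big\|=\|\nabla\mathcal D(Y+\hat a)-\hat a\|\lesssim h\sqrt k .\tag{8}$$

**Part 1.** Let $n=\nabla f(x)$, so $|n|\le2d$. Since $p\in K$, convexity gives $\langle n,x-p\rangle\ge0$. Also $\mathbb E\langle n,x-Y\rangle=0$. By (5), (8) and Lemma 1(c),
$$\mathbb E\langle n,x-p\rangle=\mathbb E\langle\nabla U_2(Y),Y-p\rangle\lesssim k .$$
Gaussian integration by parts in $\xi$, followed by truncation of $\langle n,\xi\rangle$ at $2dL$, gives
$$\tau\,\mathbb E\langle n,\bar Jn\rangle=-\mathbb E\big[\langle n,x-p\rangle\langle n,\xi\rangle\big]\le2dL\,\mathbb E\langle n,x-p\rangle+\iota\lesssim dk .$$
The claim follows from $J^2\preceq J$ and $dk/\tau=d^2/R$.

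**Part 2.** Put $z=Y+\hat a$. Integration by parts and convexity of $|D|^2/2$ give
$$\tau^2\,\mathbb E\operatorname{tr}(I-\bar J)=\mathbb E\langle\tau\xi,D(z+\tau\xi)\rangle\le\tfrac12\mathbb E|D(z+2\tau\xi)|^2\lesssim\lambda^2\varrho^2 .$$
Thus $\mathbb E\operatorname{tr}\Pi\lesssim R^{13}k$. Given $Y$, each of $e$ and $v$ has mean $h\nabla U_2$ and covariance at most $I$. Lemma 1(c) completes the bound.

**Part 3.** Let $\mathcal D_\theta=(1-\theta)\hat{\mathcal D}+\theta\mathcal D$. Outside an event of negligible probability, (7) gives
$$|a[\mathcal D_\theta]-a[\hat{\mathcal D}]|\lesssim\theta\lambda^2\varrho\le\theta k\tau .$$
We can therefore choose $\theta$ with $1/\theta\lesssim k$ so that $|a[\mathcal D_\theta]-\hat a|\le\tau/L$ outside such an event.

Two Gaussians with covariance $\tau^2I$ and means this close have likelihood ratio at most $e^2$, except with probability at most $e^{-L^2/2}$. Since $0\preceq I-\nabla P\preceq I$, it follows that
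$$I-\bar J=\nabla^2\mathcal D(Y+\hat a)\preceq e^2\,\nabla^2\mathcal D(Y+a[\mathcal D_\theta])+\iota I .$$
Freezing the maximizer in a second difference shows that, almost everywhere,
$$\nabla^2\Phi[\mathcal D_\theta](Y)\succeq\theta\,\nabla^2\mathcal D(Y+a[\mathcal D_\theta]).$$
Take $\Phi(x)=e^2\theta^{-1}\mathbb E\{\Phi[\mathcal D_\theta](Y)\mid x\}$. This is a Gaussian smoothing of a convex function, and it has the required Hessian. The growth bound follows from (7). By (7) and Lemma 1(b), outside an event of negligible probability,
$$\Phi(x)\lesssim k\lambda\varrho^2=R^9k^2h^2\le k^3h^2 .\qquad∎$$

### A.3 Proof of Theorem 2

In this section, inequalities hold up to negligible additive terms. We begin by constructing a vector field that nearly avoids the slowed directions.

**Lemma 2.** *Let $|\varphi|\le1$ be smooth with bounded derivatives, and let $\sigma^2=\operatorname{Var}_\mu\varphi$. There is a smooth field $W$ with bounded derivatives and $|W|\lesssim1$ such that $\psi=\operatorname{div}_fW$ satisfies*
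$$-\mathbb E\varphi\psi\ge\sigma^2/2,\qquad \mathbb E\big[\psi^2+|W|^2+\|\nabla W\|^2+\langle W,\nabla f\rangle^2\big]\lesssim\sigma^2,$$
$$\mathbb E\langle W(x),(I-J)W(x)\rangle\lesssim k^3h^2\sigma^2 .$$

*Proof.* First replace $f$ by a mollification. The estimates below are uniform in the mollification scale. As that scale tends to zero, the density ratio tends uniformly to one and the gradients converge boundedly almost everywhere. Since $|W|\lesssim1$, a sufficiently small scale gives the statement for $f$ itself.

Let $W=\nabla\int_0^{t_0}P_t\varphi\,dt$, where $t_0\lesssim1$ bounds the Poincaré constant by (F2). Then $\psi=P_{t_0}\varphi-\varphi$, and (F3) gives $|W|\lesssim1$. The spectral theorem gives
$$-\mathbb E\varphi\psi\ge\sigma^2/2,\qquad \mathbb E\psi^2\le\sigma^2,\qquad \mathbb E|W|^2\le t_0\sigma^2 .$$
Put $\Gamma=\|\nabla W\|^2+\langle W,\nabla^2f\,W\rangle\ge0$. By (4), $\mathbb E\Gamma\le\sigma^2$.

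We have $\operatorname{div}_f(\nabla W\,W)=\Gamma+\langle W,\nabla\psi\rangle$. Integrating by parts against a function $\Psi$ gives
$$\mathbb E\langle W,\nabla^2\Psi\,W\rangle=\mathbb E\Psi(\Gamma-\psi^2)-2\,\mathbb E\psi\langle W,\nabla\Psi\rangle .\tag{9}$$

Let $F\ge0$ be smooth and convex, with the growth bound of Proposition 1, and suppose that $F\le\kappa$ outside an event of negligible probability. We apply (9) three times.

First take $\Psi=(F-\kappa)_+^2$. The left side of (9) is at most
$$\|W\|_\infty^2\,\mathbb E\Delta\Psi=\|W\|_\infty^2\,\mathbb E\langle\nabla\Psi,\nabla f\rangle,$$
which is negligible. The terms containing $\psi$ are negligible too, and hence so is $\mathbb E\Psi\Gamma$. It follows that $\mathbb EF^2\Gamma\lesssim\kappa^2\sigma^2$.

Next take $\Psi=F^2$ and use $\nabla^2\Psi\succeq2\nabla F\nabla F^\top$. Finally take $\Psi=F$. With Cauchy–Schwarz, these two choices give
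$$\mathbb E\langle W,\nabla F\rangle^2\lesssim\kappa^2\sigma^2,\qquad \mathbb E\langle W,\nabla^2F\,W\rangle\lesssim\kappa\sigma^2 .$$
Apply the first bound to $F=f$ and the second to $F=\Phi$. ∎

We now prove the theorem. Put
$$\mathcal E=\|g\|^2-\|Tg\|^2\le2\|g\|\,\|g-Tg\|,\qquad \delta=\|g-Tg\|/h+\sqrt{\mathcal E/h}.$$
It suffices to show that $\|g\|\lesssim\delta$.

**Step 1: reduction to a function of $x$.** Write $T=AS$, where $A$ is the operator of step 1 of Algorithm 1 and $S$ is that of steps 2 and 3. In a stationary sweep, let $Z_0$ be the state after step 1 and $Z'$ the final state. With $g_0=Sg$,
$$\mathcal E=\mathbb E\{g(Z')-g_0(Z_0)\}^2+\big(\|g_0\|^2-\|Ag_0\|^2\big).\tag{10}$$
The second term is at least $h\|g_0-\mathbb E[g_0\mid x,y]\|^2$. Thus $g_0$ is within $\delta$ of a function of $(x,y)$, and $\|g-g_0\|\lesssim\delta$.

Let $g_*(Y)$ be the conditional mean of $g(Z')$ on the redrawing branch of step 2. That branch has probability $h$. The first term in (10) therefore shows that $g_0(Z_0)$ and $g(Z')$ are within $C\delta$ of $g_*(Y)$ in $L^2$. The same holds for $g(Z')$ conditionally on either branch.

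Consequently $\|g_*(Y)-\mathbb E[g_*\mid y]\|\lesssim\delta$. The expression $Y=x+he+hv$ is symmetric in $e$ and $v$, so the Efron–Stein inequality gives
$$\|g_*(Y)-\varphi(x)\|\lesssim\delta,\qquad \varphi=\mathbb E[g_*\mid x].$$
It remains to prove $\sigma\lesssim\delta$, where $\sigma^2=\operatorname{Var}_\mu\varphi$.

**Step 2: test functions.** Take $W$ and $\psi$ from Lemma 2, and set
$$\tilde W=\mathbb E[W\mid y],\qquad V=\mathbb E[W\mid Y],\qquad \tilde\psi=\mathbb E[\psi\mid y]=\operatorname{div}_{U_1}\tilde W .$$
The conditional Poincaré inequalities, with $\nabla\tilde W=h^{-2}\operatorname{Cov}(W,x\mid y)$, give
$$\|W-\tilde W\|+\|W-V\|\lesssim h\sigma,\qquad \mathbb E\|\nabla\tilde W\|^2\lesssim\sigma^2 .$$
By (4), $\mathbb E\langle\tilde W,\nabla^2U_1\tilde W\rangle\lesssim\sigma^2$. The same bound holds for $V$, since $\nabla^2U_1\preceq h^{-2}I$.

Define $b_1=\langle V,\nabla U_2(Y)-\nabla U_1(y)\rangle$, which has mean zero given $Y$. The identity
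$$0\preceq\nabla^2U_2=\mathbb E[\nabla^2U_1\mid Y]-\operatorname{Cov}(\nabla U_1\mid Y)$$
shows that $\|b_1\|\lesssim\sigma$.

With $v=(Y-y)/h$, define the following functions of $(y,Y)$:
$$\ell=\langle\tilde W,v\rangle/h,\qquad \zeta=\tilde\psi+\ell,\qquad \alpha=\langle V,\,v/h-\nabla U_2(Y)\rangle .$$
The difference $\zeta-\alpha-b_1$ is the weighted divergence of $\tilde W-V$ for the law of $y$ given $Y$. That law has potential with Hessian at most $2h^{-2}I$. So (4) gives
$$\|\zeta-\alpha\|\lesssim\sigma,\qquad \|\alpha\|\lesssim\sigma/h,\qquad \mathbb E[\zeta\mid Y]=\mathbb E[\alpha\mid Y]=0.\tag{11}$$

Lemma 2 also gives $\mathbb E|\Pi V|^2\lesssim k^3h^2\sigma^2$ and $\mathbb E\langle V,\nabla f\rangle^2\lesssim k^2\sigma^2$. Using $|\nabla f|\le2d$, $|\mathbb E[e\mid Y]|\le2k$ and $\operatorname{Cov}(e\mid Y)\preceq I$, we obtain
$$h^{-2}\,\mathbb E\langle V,n_j\rangle^2\lesssim k^5\sigma^2\qquad(j=1,2).\tag{12}$$
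If $n_1\ne0$, then $|n_1|\ge2k/\sqrt R$. Outside the event $|e|<\sqrt d-L$, which has negligible probability, $|n_2|\ge h(\sqrt d-L)$. When $\sqrt d\ge2L$, the equality $k^5=\sqrt d$ therefore gives
$$\Theta:=\sum_j\mathbb E\frac{\langle V,n_j\rangle^2}{h^2|n_j|}\lesssim\frac{\sigma^2}{h},\tag{13}$$
with $0/0=0$. When $\sqrt d<2L$, all powers of $d$ are $\lesssim1$, and (13) follows from (12) and $\langle V,n_j\rangle^2/|n_j|\le|V|\,|\langle V,n_j\rangle|$.

**Step 3: the change over one sweep.** As a function of the state, $\ell$ satisfies $A\ell=(1-h)\ell$ and $\mathbb E[\ell\mid x,y]=0$. Hence
$$|\langle g-g_0,\ell\rangle|=|\langle g-Tg,\ell\rangle-h\langle g_0,\ell\rangle|\lesssim\sigma\delta .$$
Step 3 of the algorithm reverses $v$, so $\ell(Z')=\tilde\psi(y')-\zeta(y',Y)$. By stationarity,
$$\langle g-g_0,\ell\rangle=\langle g+g_0,\tilde\psi\rangle-\mathbb E\big[g(Z')\zeta(y',Y)+g_0(Z_0)\zeta(y_0,Y)\big].$$
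By Step 1 of this proof, the first term on the right is $2\,\mathbb E\varphi\psi$ up to an error $\lesssim\sigma\delta$.

By (11) and the closeness to $g_*(Y)$, we may replace $\zeta$ by $\alpha$ with an error of the same order. The redrawing branch then contributes at most $Ch\delta\|\alpha\|\lesssim\sigma\delta$.

Now condition on the half-turn branch. Let $M_t$ be the conditional mean of $g(Z')$ given the history up to time $t$, including $\Omega$ and the initial $w$. We have shown that
$$\sigma^2\lesssim\sigma\delta+\big|\mathbb E[M_\pi\alpha_\pi+M_0\alpha_0]\big|.\tag{14}$$
By (10) and Step 1,
$$\mathbb E(M_\pi-M_0)^2\le2h\delta^2,\qquad \|M_t-g_*(Y)\|\lesssim\delta .\tag{15}$$

**Step 4: the half-turn.** Put $F_t=\alpha_t\cos t+h^{-1}\langle V,w_t\rangle\sin t$, so that $F_0=\alpha_0$ and $F_\pi=-\alpha_\pi$. The flow conserves $\langle V,v\rangle\cos t+\langle V,w\rangle\sin t$. Therefore
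$$dF_t=(b_1+b_2+b_3)\sin t\,dt+dX_t ,$$
where $X$ is the compensated bounce martingale and
$$b_2=\langle V,\nabla U_1(y)-(n_1+n_2)/h\rangle,\qquad b_3=h^{-1}\sum_j\langle V,n_j\rangle\{1-\chi(u_j)\}.$$
Here $u_j=\langle w,n_j\rangle/|n_j|$ and $\chi(u)=u_+(u+\sqrt{\pi/2})$. The Gaussian mean of $\chi$ is one. It follows that
$$-\mathbb E[M_\pi\alpha_\pi+M_0\alpha_0]=\int_0^\pi\mathbb E\big[M_t(b_1+b_2+b_3)\big]\sin t\,dt+\mathbb E\big[(M_\pi-M_0)X_\pi\big].$$

We bound the four contributions. By the Markov property, $M_t$ is a function of $(t,Y,\Omega,x_t,y_t,w_t)$. By (15), the expected sum of its squared jumps is at most $2h\delta^2$.

*The martingale.* We have $\mathbb EX_\pi^2\le C\Theta$. By (13) and (15), its contribution is $\lesssim\sigma\delta$.

*The term $b_1$.* It has mean zero given $Y$ and norm $\lesssim\sigma$. By (15), it contributes $\lesssim\sigma\delta$.

*The term $b_2$.* By (5), it has mean zero over $x$ when the other variables are fixed. The jumps that redraw $x$ give
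$$k^{-2}\int_0^\pi\mathbb E\operatorname{Var}_x(M_t)\,dt\le h\delta^2 .$$
By (12), its contribution is $\lesssim\sqrt{hk^7}\,\sigma\delta\le\sigma\delta$.

*The term $b_3$.* Fix $j$ and every variable except $u_j$, and write $M_t=\mathsf m(u_j)$. Let
$$\mathcal V_j=\mathbb E\{\mathsf m(\rho)-\mathsf m(-\rho')\}^2,$$
where $\rho,\rho'$ are independent Rayleigh variables. The bounce jumps give $\int_0^\pi\mathbb E[\,|n_j|\mathcal V_j\,]\,dt\le Ch\delta^2$.

For a standard Gaussian $u$ and $\mathsf m_0=\mathbb E\,\mathsf m(\rho)$, we have $\mathbb E[\,|u|\{\mathsf m(u)-\mathsf m_0\}^2]\le C\mathcal V_j$. Discard the event $|u|<e^{-L^2}$ and apply Cauchy–Schwarz with weight $|u|$. This gives
$$\big|\mathbb E[\mathsf m(u)\{1-\chi(u)\}]\big|\le CL\sqrt{\mathcal V_j}+\iota .$$
A second application of Cauchy–Schwarz bounds the contribution of $b_3$ by $CL\delta\sqrt{h\Theta}\lesssim\sigma\delta$.

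Substituting these bounds into (14) gives $\sigma^2\lesssim\sigma\delta$, which completes the proof. ∎

### A.4 Proof of Theorem 1

Call the algorithm *ideal* if it has exact products with $J$ and exact conditional redraws. By (F5), each redraw can be implemented to negligible error with $\lesssim k^2$ expected projections, and we charge it this cost. To redraw $(x,y)$ given $Y$, first draw $x$ and then the Gaussian $y$.

**Lemma 3.** *A stationary ideal sweep can be simulated with $\lesssim k/\sqrt R$ expected projections and products with $J$.*

*Proof.* Calibration costs $\lesssim q\lambda\lesssim k/R$. Redraws have total expected cost $\lesssim1$. By Proposition 1,
$$\|n_1\|\lesssim k/\sqrt R,\qquad \|n_2\|\lesssim R^{13/2}\sqrt k\le k/\sqrt R .$$
The expected number of jumps is therefore $\lesssim k/\sqrt R$.

Between jumps,
$$x(t)=x+h\Omega\Delta_t,\qquad e(t)=e+\Pi\Delta_t,\qquad \Delta_t=w\sin t+v(1-\cos t).$$
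A bounded number of products after each jump thus determines the path and the rate of the second bounce. It remains to find the bounces of the first kind.

Consider an interval of length $s\le1/8$, with state $(x,y,w)$ at its left endpoint. Draw $u$ uniformly from $[1,2]$. Call the interval *certified* if $f\le f(x)+u$ at the three points
$$x(8s),\qquad x+32s^2h\Omega v,\qquad x-32s^2h\Omega v,$$
where $x(8s)$ is computed without jumps.

For $0\le t\le s$, the point $x(t)+s\dot x(t)$ can be written as
$$x+\beta_1\{x(8s)-x\}+\beta_2h\Omega v,\qquad 0\le\beta_1\le\tfrac12,\quad |\beta_2|\le16s^2 .$$
It therefore lies in the convex hull of $x$ and the three test points. On a certified interval, until the first jump, convexity and $f\ge0$ give
$$\langle w,n_1\rangle=\langle\nabla f(x(t)),\dot x(t)\rangle\le\frac{f(x(t)+s\dot x(t))}{s}\le\frac{f(x)+2}{s}.$$
Poisson thinning then needs at most $f(x)+2$ expected projections on that interval.

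We next bound the probability that a fixed interval is not certified. Each of $x\pm hv$ has the law of $y$. Lemma 1(b) and Proposition 1 thus give $\mathbb Ef(x\pm h\Omega v)\lesssim R^7k^{3/2}$. By convexity and Markov's inequality, the last two tests fail with probability $\lesssim s^2R^7k^{3/2}$.

For the first test, the flow without jumps changes the stationary density in $L^1$ at rate at most $\mathbb E|\langle w,n_1+n_2\rangle|$. Hence $G$ increases by more than $1/2$ in time $8s$ with probability $\lesssim sk/\sqrt R$.

The change in $|e|^2/2$ is at least $\langle\Pi e,\Delta_{8s}\rangle$. By Proposition 1, this has expected absolute value $\lesssim s\|n_2\|+s^2R^{13}k$. Since $f=G-|e|^2/2$, we conclude that
$$\Pr(\text{not certified})\lesssim\min\{1,\ sk/\sqrt R+s^2R^7k^{3/2}\}\lesssim s\big(k/\sqrt R+R^{7/2}k^{3/4}\big)\lesssim sk/\sqrt R .$$

Process the dyadic subintervals of $[0,\pi]$ from left to right, splitting any that is not certified. Stop splitting at length about $1/d$. On these shortest intervals, use the rate bound $2k(|w|^2+|v|^2)^{1/2}$. After a jump, finish the current shortest interval in the same way, and cover the rest of the interrupted interval by $O(\log d)$ dyadic intervals.

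Each of the $O(\log d)$ levels has $\lesssim k/\sqrt R$ uncertified intervals on average, and each jump creates $O(\log d)$ further intervals. Outside an event of negligible probability, $f\le L^2$ at all grid times. Each processed interval then costs $\lesssim1$ in expectation. ∎

The next lemma removes the need for derivatives.

**Lemma 4.** *For every $\eta>0$ there is a choice of $J$ satisfying (2) with the following property. Outside an event of probability $\eta$, for each unit vector $u$, two projections and fresh randomness give $Ju$ to within $\eta$ with probability at least $1-\eta$. The procedure depends only on $d$ and $\eta$.*

*Proof.* Fix $\kappa\in(0,1/2)$ and an integer $r$, and put $\tau_i=\tau\kappa^i$. Let $P^{(i)}(z)=\mathbb EP(z+\tau_i\xi)$. For a standard Brownian motion $B$, set
$$z_i=Y+\hat a+B(\tau^2-\tau_i^2),\qquad J_i=\nabla P^{(i)}(z_i).$$
The matrices $J_i$ form a martingale with $J_0=\bar J$ and $0\preceq J_i\preceq I$. Choose $i$ uniformly from $\{0,\dots,r-1\}$ and take $J=J_i$. Then (2) holds, and $\mathbb E\|J_{i+1}-J_i\|^2\le d/r$.

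For each product, draw a fresh $z'$ from the law of $z_{i+1}$ given $z_i$. Return $\{P(z'+tu)-P(z')\}/t$, where $t=\sqrt\kappa\,\tau_i$.

Replacing $P$ by $P^{(i+1)}$ changes this quotient by at most $2\sqrt{\kappa d}$. For $0\le s\le t$, the laws of $z'+su$ and $z'$ are within $C\sqrt\kappa$ in total variation. Uniformly in $u$, the conditional mean squared error is therefore at most
$$C\big(\mathbb E[\|J_{i+1}-J_i\|^2\mid i,z_i]+\kappa d+\sqrt\kappa\big).$$
Take $\kappa$ small and $r$ large, and apply Markov's inequality twice. ∎

We now prove the theorem.

**The ideal algorithm.** Let $\mathcal K=n^{-1}\sum_{j<n}T^j$, which corresponds to a uniformly random number of sweeps. Then $\|(I-T)\mathcal Kg\|\le2\|g\|/n$. By Theorem 2, there is $n\lesssim1/h$ such that
$$\|\mathcal Kg\|\le\tfrac12\|g\|+\iota$$
for all mean-zero $g$ with $|g|\le1$.

A *block* consists of $\lceil L^2\rceil$ applications of $\mathcal K$, followed by a redraw of $x$ given $y$. By duality, a block sends any measure bounded by $2M\boldsymbol\pi$ to its total mass times $\boldsymbol\pi$, up to negligible total variation error.

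Start from the given point and draw $y$ and $v$. Since $\mu(K)\ge1/2$, the initial law is at most $2M\boldsymbol\pi$. Run blocks until one ends with $x\in K$, and output that $x$. Stop after $\lceil\log_2(4/\varepsilon)\rceil$ blocks in any case. The restriction of $\mu$ to $K$ is uniform, so the output error is at most $\varepsilon/4+\iota$.

The law at every sweep is at most $2M\boldsymbol\pi$. By Lemma 3, the expected cost is at most some
$$Q\lesssim Mh^{-1}k/\sqrt R=M\,d^{\,1-1/680}.$$

**Implementation with projections only.** Use (F5) for the redraws and Lemma 4 for the products. Abort after $10Q/\varepsilon$ calls, which affects the ideal run with probability at most $\varepsilon/10$. We claim that, for $\eta$ small enough in terms of $(d,M,\varepsilon)$, the implemented and ideal runs can be coupled to make the same decisions and return the same output with probability at least $1-\varepsilon/10$.

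Simulate all bounces by thinning, adding one to each rate bound. There is a number $C_1=C_1(d,M,\varepsilon)$, independent of $K$ and $\eta$, such that the ideal run has all of the following properties with probability at least $1-\varepsilon/40$.

- The number of operations and the norms of all states are at most $C_1$.
- Every comparison within a sweep is decided with margin at least $1/C_1$. This holds because each comparison involves a fresh uniform threshold or an exponential waiting time.
- Every evaluation of $\nabla f$ occurs at distance at least $1/C_1$ from $\partial K$. This holds because the candidate times have bounded intensity on bounded states, and the $t$-neighborhood of $\partial K$ has $\mu$-measure $O(dt)$ for $t\le1/d$.
- Every bounce has $|n_j|\ge1/C_1$. This holds because the bounce rate is at most $|w|\,|n_j|$.

On this event, all flows, rates, waiting times and bounce maps are Lipschitz near the values used, with constants depending only on $(d,M,\varepsilon)$. Give both runs the same random inputs for these operations.

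The law of each conditional redraw is Lipschitz in total variation as a function of the current state, and so is the law of $Y$ in step 1. Couple these draws maximally. When $Y$ agrees, both runs can use the same $\hat a$ and the same $J$.

By induction over the at most $C_1$ operations, the discrepancy between the runs and the probability of a failed coupling tend to zero with $\eta$, uniformly in $K$. The errors from (F5) add a negligible amount. The redraw at the end of a block makes the two values of $x$ equal, which proves the claim.

The implemented algorithm thus has total variation error at most $\varepsilon$. Its expected cost is at most $Q+(\varepsilon/10)(10Q/\varepsilon)=2Q$. ∎
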